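\documentclass[12pt]{article}
\usepackage{amssymb,latexsym,amsmath}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\D{\mathbb D}
\def\T{\mathbb T}
\def\done{\hfill$\Box$\par\vspace{.1in}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]

\begin{document}

\title{The Mues conjecture for small functions and for logarithmic derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is proved that the deficiencies of the derivative of a transcendental meromorphic function, taken over all small functions, have sum at most $1$. This extends Yamanoi's solution of the Mues conjecture from constant to moving targets. The same bound is established for the finite deficient values of $f^{(k)}/f$, subject to a sharp growth condition.
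\end{abstract}

\section{Introduction and results}

Let $g$ be a transcendental meromorphic function on $\C$, and adopt the notation of \cite{Hay2}. A meromorphic function $a$ is called small with respect to $g$ if $T(r,a) = o(T(r,g))$ as $r \to \infty$ outside a set of finite logarithmic measure. These functions form a field $\mathcal{S}(g)$, which contains the finite constants, and the deficiency of $a \in \mathcal{S}(g)$ is
$$
\delta(a,g) = \liminf_{r \to \infty} \frac{m(r, 1/(g-a))}{T(r,g)} .
$$
Answering a question of Nevanlinna, Osgood \cite{Os} and Steinmetz \cite{St} showed that the sum of these deficiencies is at most $2$. The second main theorem for small functions with truncated counting functions is due to Yamanoi \cite{Ya1}.

More can be said when $g = f^{(k)}$, where $f$ is meromorphic and $k \in \N$. Every pole of $g$ then has multiplicity at least $k+1$, from which Hayman \cite{Hay1} deduced that the deficiencies of finite values have sum at most $(k+2)/(k+1)$. In 1971 Mues \cite{Mu} conjectured that the correct bound is $1$. The estimate $(2k+2)/(2k+1)$ was obtained by Ishizaki \cite{Is} and Yang \cite{Yang}, and the conjecture was eventually proved by Yamanoi.

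\begin{thm}[\cite{Ya2}]\label{thmY}
Let $f$ be a transcendental meromorphic function in the plane and let $k \in \N$. Then
$\sum_{a \in \C} \delta(a, f^{(k)}) \leq 1$.
\end{thm}

This leaves Nevanlinna's question open for derivatives: does Theorem \ref{thmY} survive when constants are replaced by small functions? Hayman's bound does so, by \cite{Ya1}. However, Theorem \ref{thmY} is derived in \cite{Ya2} from the Gol'dberg conjecture on the zeros of $f''$, and the derivation uses the fact that $f''$ is small where $f'$ is close to a constant. A general small function is not annihilated by differentiation, and need not have a meromorphic primitive. The first result gives an affirmative answer, and shows that what matters is the absence of residues. Denote by $N_{\rm res}(r,g)$ the integrated counting function of those poles of $g$ at which the residue is not zero, each counted once.

\begin{thm}\label{thm1}
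Let $g$ be a transcendental meromorphic function in the plane such that $N_{\rm res}(r,g) = o(T(r,g))$ as $r \to \infty$ outside a set of finite logarithmic measure. Then
$$
\sum_{a \in \mathcal{S}(g)} \delta(a,g) \leq 1 .
$$
\end{thm}

\begin{cor}\label{cor1}
If $f$ is a transcendental meromorphic function in the plane and $k \in \N$ then
$$
\sum_{a \in \mathcal{S}(f^{(k)})} \delta(a, f^{(k)}) \leq 1 .
$$
\end{cor}

No assumption is made on the order of growth, nor on the residues of the small functions, and the bound is attained (Example I in Section \ref{exa}). The method also applies to $f^{(k)}/f$, although here every pole may be simple.

\begin{thm}\label{thm2}
Let $f \not\equiv 0$ be meromorphic in the plane, let $k \in \N$, and assume that $g = f^{(k)}/f$ satisfies
\begin{equation}\label{growth}
\limsup_{r \to \infty} \frac{T(r,g)}{r} = + \infty .
\end{equation}
Then $\sum_{a \in \C} \delta(a,g) \leq 1$.
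\end{thm}

Condition (\ref{growth}) is sharp for every $k$, by Example II, while Example III shows that Theorem~\ref{thm2} does not extend to small functions.

The proofs make no use of \cite{Ya1,Ya2}, and so include a new proof of Theorem \ref{thmY}. They are set in the potential-theoretic framework of Eremenko and Sodin \cite{ES}. In outline, a deficiency sum greater than $1$ forces two regions, in which $g$ is close to $a_1$ and $a_2$ respectively, to share a boundary set having substantial harmonic measure from both sides. As in the theorem of Bishop, Carleson, Garnett and Jones \cite{BCGJ}, a substantial part of this set is rectifiable. Estimates for the Cauchy integral then locate a small disc which meets both regions and on which $a_2 - a_1$ is nearly constant. On this disc, integrating $g$ from the two sides gives incompatible results. Comparisons of this last kind were used by Langley \cite{La1} in work on the zeros of $f''$, and the integration of $f^{(k)} = gf$ along paths of controlled length, in sets where $g$ is small, appears in \cite{La2}.

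\section{Examples for Theorems \ref{thm1} and \ref{thm2}}\label{exa}

\noindent
\textbf{Example I.} Let $\alpha$ be a non-constant meromorphic function with $T(r,\alpha) = o(r)$, and set $f = \alpha/(1+e^{-z})$. Then $T(r,f') \sim 2r/\pi$ and
$$
f' = \frac{\alpha' + (\alpha + \alpha')e^{-z}}{(1+e^{-z})^2}, \quad
f' - \alpha' = \frac{e^{-z}(\alpha - \alpha' - \alpha' e^{-z})}{(1+e^{-z})^2} .
$$
Hence $\delta(0,f')$ and $\delta(\alpha',f')$ are each at least $1/2$, and equality holds in Corollary \ref{cor1}.
\done

\noindent
\textbf{Example II.} If $f = 1+e^z$ then $g = f^{(k)}/f = e^z/(1+e^z)$ omits $0$ and $1$, and $T(r,g) \sim r/\pi$. Thus (\ref{growth}) cannot be weakened. Moreover, all poles of $g^{k+1}$ have multiplicity $k+1$, and $\delta(0,g^{k+1}) + \delta(1,g^{k+1}) = (k+2)/(k+1)$. The hypothesis on residues in Theorem \ref{thm1} therefore cannot be replaced by a lower bound for the multiplicities.
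\done

\noindent
\textbf{Example III.} Let $f = 1 + \exp(e^z)$ and $g = f'/f$. Then (\ref{growth}) holds, but neither $g$ nor $g - e^z = -e^z/f$ has zeros, so that $\delta(0,g) + \delta(e^z,g) = 2$.
\done

\section{Preliminaries}

Write $D(x,r)$ and $S(x,r)$ for the open disc and the circle with centre $x$ and radius $r$, and let $\D = D(0,1)$ and $\T = S(0,1)$. The Riesz measure of $u$ is $\Delta u/2\pi$, and the lattice minimum and maximum of measures are denoted by $\wedge$ and $\vee$. If $\varphi \not\equiv 0$ is meromorphic on a disc $Q$ of radius $R$, let $n(Q,\varphi)$ be the number of its poles in $Q$, counting multiplicity, and put
$$
\| \varphi \|_Q = \frac1{R^2} \int_Q \big| \log |\varphi| \big| \, dA + n(Q,\varphi) + n(Q,1/\varphi) .
$$

The first lemma is a special case of the theorem of Eremenko, Fuglede and Sodin on lower envelopes.

\begin{lem}[\cite{EFS}]\label{lemEFS}
Let $u_1, \ldots, u_q$ be subharmonic on a disc, and assume that $\min\{u_i,u_j\}$ is subharmonic for all $i$ and $j$. Then $\min\{u_1, \ldots, u_q\}$ has non-negative Riesz measure.
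\end{lem}

The second is the Carleman-Tsuji estimate \cite[p.116]{Ts}; see also \cite[Ch. 8]{Hay3}.

\begin{lem}\label{lemTs}
Let $H$ be continuous and subharmonic on $D(x,d)$, with $0 \leq H \leq 1$, and assume that $H$ has a zero on $S(x,t)$ for each $t \in (0,d)$. Let $\theta(t)$ be the angular measure of the part of $S(x,t)$ on which $H > 0$. Then, for $0 < s < d/4$ and with $C$ an absolute constant,
$$
\max_{S(x,s)} H \leq C \exp \left( - \pi \int_{2s}^{d/2} \frac{dt}{t\theta(t)} \right) \leq 2C \sqrt{s/d} .
$$
\end{lem}

A rectifiable curve will be called $C_1$-regular if its length inside every disc $D(x,t)$ is at most $C_1 t$. David \cite{Da} proved that the Cauchy integral is bounded on $L^2$ of such a curve. By Calder\'on-Zygmund theory \cite[Ch. 2]{To}, it then maps finite measures on $\C$ boundedly into weak $L^1$ of the curve, and the case of point masses reads as follows.

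\begin{lem}[\cite{Da,To}]\label{lemDa}
Let $\Gamma$ be a $C_1$-regular curve, let $Z \subseteq \C$ be finite, and let $m_w \in \R$ for $w \in Z$. Then for $\lambda > 0$ the set of $x \in \Gamma$ with
$\left| \sum_{w \in Z} m_w/(x-w) \right| > \lambda$ has length at most $C \lambda^{-1} \sum_{w \in Z} |m_w|$, where $C$ depends only on $C_1$.
\end{lem}

The last lemma is a quantitative version of results of Makarov and Pommerenke on harmonic and linear measure \cite{Ma,Po}, and its proof uses Makarov's dyadic martingale.

\begin{lem}\label{lemcurve}
Let $G \subseteq \D$ be a simply connected domain with locally connected boundary, and let $\omega$ be harmonic measure for $G$ at $p \in G$. Let $\sigma \leq \omega$ be a positive measure with $\sigma(\C) \geq c_0 > 0$ and $\sigma(D(x,t)) \leq C_0 t$ for all $x$ and $t$. Then there exists a $C_1$-regular curve $\Gamma \subseteq \overline{\D}$ with $\sigma(\Gamma) \geq c_0/2$, where $C_1$ depends only on $c_0$ and $C_0$.
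\end{lem}
\textit{Proof.} All constants will depend only on $c_0$ and $C_0$. Let $\phi$ map $\D$ conformally onto $G$, with $\phi(0) = p$, and extend $\phi$ continuously to $\T$. Give $\T$ normalised Lebesgue measure $|\cdot|$ and set $\vartheta = (d\sigma/d\omega) \circ \phi$, so that $0 \leq \vartheta \leq 1$ and $\int_\T \vartheta \geq c_0$. For a dyadic arc $I$ with midpoint $\zeta_I$ let $z_I = (1-|I|)\zeta_I$. Call $I$ light if $\int_I \vartheta < c_0|I|/4$. The integral of $\vartheta$ over the union of the light arcs is at most $c_0/4$.

By Beurling's projection theorem \cite[Ch. III]{GM} and Koebe's estimates, there is a constant $C$ such that $\phi$ maps all of $I$, apart from a set of measure at most $c_0|I|/8$, into the disc of centre $\phi(z_I)$ and radius $C|I| |\phi'(z_I)|$. If $I$ is not light then this disc has $\sigma$-measure at least $c_0|I|/8$, and so
\begin{equation}\label{philow}
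|\phi'(z_I)| \geq c > 0 .
\end{equation}

Since $\log \phi'$ has universally bounded Bloch seminorm, the limits
$$
m_I = \lim_{r \to 1} \frac1{|I|} \int_I \log |\phi'(r\zeta)|
$$
exist, form a dyadic martingale with bounded increments, and differ from $\log|\phi'(z_I)|$ by at most an absolute constant \cite{Ma}. Stop this martingale on reaching a light arc. The stopped martingale is bounded below, by (\ref{philow}), and starts at $\log|\phi'(0)| \leq 0$. Hence the maximal inequality gives a constant which it exceeds only on a set of measure at most $c_0/4$. Deleting this set and the light arcs leaves $E \subseteq \T$ with $\int_E \vartheta \geq c_0/2$, such that $c \leq |\phi'(z_I)| \leq C$ for every dyadic arc $I$ which meets $E$.

Set $\rho(\zeta) = 1 - \dist(\zeta,E)/4$ for $\zeta \in \T$. Each point $r\zeta$ with $0 \leq r < \rho(\zeta)$ lies at bounded hyperbolic distance from one of these $z_I$. Thus, with new constants, $c \leq |\phi'| \leq C$ at all such points, and $\gamma(\zeta) = \phi(\rho(\zeta)\zeta)$ is a Lipschitz parametrisation of a curve $\Gamma$ containing $\phi(E)$. In particular $\sigma(\Gamma) \geq c_0/2$. Finally, let $0 < t \leq 1$ and $F = \gamma^{-1}(D(x,t))$. The set
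$\{ r\rho(\zeta)\zeta : \zeta \in F, \ 1 - t/2 < r < 1 \}$
is mapped injectively by $\phi$ onto a subset of $D(x,Ct)$ of area at least $ct|F|$. Therefore $|F| \leq Ct$, which proves that $\Gamma$ is regular.
\done

\section{Level sets with a common boundary}\label{common}

This section concerns a sequence of configurations, the index of which is suppressed. All limits are taken along the sequence, and ``fixed'' means independent of the index. Each configuration consists of a number $M > 0$ and functions $g, a_1, a_2$ meromorphic on $\D$, with $b = a_2 - a_1 \not\equiv 0$, such that
\begin{equation}\label{small}
M \to \infty, \quad \|b\|_\D + n(\D,a_1) + n(\D,a_2) = o(M) .
\end{equation}
It is assumed further that one of the following holds throughout the sequence.
\\
(A) The number of poles of $g$ with non-zero residue is $o(M)$.
\\
(B) The $a_j$ are fixed constants and $f^{(k)} = R^k g f$, where $k \in \N$ is fixed, $f \not\equiv 0$ is meromorphic on $\D$, and $0 < R = o(M)$.

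\begin{prop}\label{prop1}
Fix $K \geq 1$ and an open disc $\Omega$ with closure in $\D$. For each configuration let $H_1, H_2$ be continuous, non-negative and subharmonic on $\Omega$, with a fixed bound on each compact subset. Assume that the sets $W_j = \{ z \in \Omega : H_j(z) > 0 \}$ are disjoint, and that $\partial W_1 \cup \partial W_2$ consists of finitely many analytic arcs, meeting only at their end-points, with $W_j$ on at most one side of each arc. Assume also that
\begin{equation}\label{decay}
H_j \ \text{is harmonic and} \quad \left| \frac{g-a_j}{b} \right| \leq 2K e^{-MH_j} \quad \text{on } W_j .
\end{equation}
Then the Riesz measures $\tau_j$ of the $H_j$ satisfy $(\tau_1 \wedge \tau_2)(X) \to 0$ for every compact $X \subseteq \Omega$.
\end{prop}

To prove Proposition \ref{prop1}, suppose that the conclusion fails for a closed disc $X \subseteq \Omega$, and let $\tau$ be the restriction of $\tau_1 \wedge \tau_2$ to $X$. After passing to a subsequence it may be assumed that $\tau(X) \geq c$. Here and for the rest of the section $c$ and $C$ denote fixed positive constants, not always the same.

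The measure $2\pi\tau_j$ is arc length on $\partial W_j \cap \Omega$ multiplied by the inner normal derivative of $H_j$. By the maximum principle, the closure of each component of $W_j$ meets $\partial\Omega$. Hence if $x \in \overline{W_j}$ then every circle in $\Omega$ with centre $x$ meets $W_j$. Write $\beta_j(x,t)$ for the maximum of $H_j$ on $S(x,t)$.

\begin{lem}\label{lem1}
If $x \in \supp\tau$ and $0 < t \leq c$ then
\begin{equation}\label{product}
\beta_1(x,t)\beta_2(x,t) \leq Ct^2, \quad \tau(D(x,t)) \leq C\beta_j(x,2t) \quad (j = 1,2).
\end{equation}
Moreover, $\tau(D(x,t)) \leq Ct$ for all $x \in \C$ and $t > 0$.
\end{lem}
\textit{Proof.} Lemma \ref{lemTs} applies at $x$ to both $H_j$, with a fixed $d$. The corresponding angular measures satisfy $\theta_1 + \theta_2 \leq 2\pi$, so that $\pi/\theta_1 + \pi/\theta_2 \geq 2$. This gives the first inequality of (\ref{product}), and the second comes from Jensen's formula. Together they prove the last assertion for $x \in \supp\tau$ and small $t$, and the general case follows.
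\done

\begin{lem}\label{lem2}
There exists a $C$-regular curve $\Gamma \subseteq \overline{\D}$ with $\tau(\Gamma) \geq c$.
\end{lem}
\textit{Proof.} The open set $O = \Omega \setminus \overline{W_2}$ contains $W_1$ and has connected complement, so its components are simply connected. Furthermore, $H_1 = 0$ on $\partial O \cap \Omega$, and $\supp\tau \subseteq \partial O$. Fix an open disc $X' \supseteq X$ with closure in $\Omega$. Lemma \ref{lemTs} gives $H_1(z) \leq C \dist(z,\partial O)^{1/2}$ for $z \in O \cap \partial X'$. Hence, given $\eta > 0$, the part of $\partial X'$ on which $H_1 \geq \eta$ can be covered by discs $D(p_i,\varrho)$ with $D(p_i,2\varrho) \subseteq O$, the number of which is bounded in terms of $\eta$. Let $G_i$ and $\omega_i$ be the Green's function and harmonic measure at $p_i$ for the component of $O$ containing $p_i$, with $G_i = 0$ elsewhere. Then $G_i \geq \log 2$ on $D(p_i,\varrho)$.

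Let $H_0$ solve the Dirichlet problem on $O \cap X'$ with boundary values $\min\{H_1,\eta\}$, and set $H_0 = 0$ on $X' \setminus O$. Since $H_0$ is subharmonic on $X'$ and $0 \leq H_0 \leq \eta$, its Riesz measure $\tau_0$ satisfies $\tau_0(X) \leq C\eta$. Fix $\eta$ so small that $\tau_0(X) \leq \tau(X)/2$. The maximum principle gives $H_1 \leq H_0 + C\sum G_i$ on $O \cap X'$, and comparing normal derivatives on $\partial O$ yields $\tau \leq \tau_0 + C \sum \omega_i$. Thus $\sigma = \tau \wedge \omega_i$ has mass at least $c$ for some $i$, and it remains only to apply Lemmas \ref{lemcurve} and \ref{lem1}.
\done

Now let $\Lambda \geq 1$ be fixed and large, and set $s = \Lambda/M$. The constants $c$ and $C$ will not depend on $\Lambda$, but the index will be assumed large in terms of $\Lambda$. Let $Z$ consist of the zeros and poles of $b$, the poles of $a_1$ and $a_2$ and, in case (A), the poles of $g$ with non-zero residue.

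\begin{lem}\label{lem3}
There exists $x \in \supp\tau$ such that $\tau(D(x,s)) \geq cs$, the disc $D(x,4s)$ does not meet $Z$, and
\begin{equation}\label{gooddisc}
\left| \frac{b(z)}{b(x)} - 1 \right| \leq \frac12, \quad H_j(z) \leq Cs \quad \text{for } z \in D(x,4s), \ j = 1,2.
\end{equation}
\end{lem}
\textit{Proof.} Let $m_w$ be the order of $b$ at $w \in Z$, so that $\sum |m_w| = o(M)$ by (\ref{small}). The function $\log|b(z)| - \sum m_w \log|z-w|$ is harmonic on $\D$, with $L^1$ norm $o(M)$. Therefore
\begin{equation}\label{logder}
\frac{b'(z)}{b(z)} = \sum_{w \in Z} \frac{m_w}{z-w} + o(M),
\end{equation}
uniformly on compact subsets of $\D$. Call $x \in \Gamma \cap \supp\tau$ good if
\begin{equation}\label{good}
\dist(x,Z) > 8s, \quad s \left| \sum_{w \in Z} \frac{m_w}{x-w} \right| \leq \frac1{200}, \quad s^2 \sum_{w \in Z} \frac{|m_w|}{|x-w|^2} \leq \frac1{200} .
\end{equation}
By Lemma \ref{lem1}, the first condition fails on a set of $\tau$-measure $s \cdot o(M) = o(1)$. By Lemma~\ref{lemDa}, the second fails on a subset of $\Gamma$ of length $o(1)$, and so of $\tau$-measure $o(1)$. Lemma \ref{lem1} also gives
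$$
\int_{|x-w| > 8s} \frac{d\tau(x)}{|x-w|^2} \leq \frac{C}{s} ,
$$
so the points which satisfy the first condition but not the third have $\tau$-measure $o(1)$. Hence the good points have $\tau$-measure at least $c$. Since $\Gamma$ can be divided into at most $C/s$ arcs of length less than $s$, there is a good point $x$ with $\tau(D(x,s)) \geq cs$.

For $z \in D(x,4s)$ and $w \in Z$, the difference between $1/(z-w)$ and $1/(x-w)$ has modulus at most $8s/|x-w|^2$. Thus (\ref{logder}) and (\ref{good}) give $s|b'(z)/b(z)| \leq 1/20$, and integration proves the first part of (\ref{gooddisc}). The second inequality of (\ref{product}) shows that both $\beta_j(x,4s)$ are at least $cs$, and the first then shows that both are at most $Cs$.
\done

Write $z = x + s\zeta$ and transfer all functions and measures to the $\zeta$-plane. Divide $H_j$, $\tau_j$ and $\tau$ by $s$, retaining the same names, and let $b_0$ be the value of $b$ at $\zeta = 0$. Then $0 \leq H_j \leq C$ and $|b/b_0 - 1| \leq 1/2$ on $D(0,4)$, while
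\begin{equation}\label{scaled}
\tau(\D) \geq c, \quad \tau(D(y,t)) \leq Ct \quad (y \in \C, \ t > 0),
\end{equation}
and (\ref{decay}) becomes
\begin{equation}\label{decay2}
|g - a_j| \leq C|b_0| e^{-\Lambda H_j} \quad \text{on } \overline{W_j} \cap D(0,4).
\end{equation}

\begin{lem}\label{lem4}
There exist $p_1, p_2 \in D(0,3)$ and $Y \subseteq \D$, with $\tau(Y) \geq c$, having the following property. For $j = 1,2$, each $y \in Y$ can be joined to $p_j$ by a path $\gamma_j$ in $\overline{W_j} \cap D(0,3)$, of length at most $C$, such that
\begin{equation}\label{pathint}
\int_{\gamma_j} |g - a_j| \, |d\zeta| \leq C|b_0| \Lambda^{-1/2} .
\end{equation}
\end{lem}
\textit{Proof.} As $H_j$ is bounded and subharmonic on $D(0,4)$, the integral of $|\nabla H_j|$ over $D(0,3)$ is at most $C$. Choose $\rho \in (2,3)$ such that both $H_j$ have total variation at most $C$ on $S(0,\rho)$.

From all but finitely many $y \in \partial W_j \cap \D$ there issues a curve of steepest ascent of $H_j$. At most countably many of these curves end at a critical point. The others reach $S(0,\rho)$, where they are stopped, and they are pairwise disjoint. Parametrise such a curve as $\zeta(t)$, $0 \leq t \leq t_j(y)$, where $H_j(\zeta(t)) = t$, and set
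$$
e_j(y) = \int_0^{t_j(y)} |\zeta'(t)|^2 \, dt .
$$
The conjugate function of $H_j$ is constant along each curve, and its differential along $\partial W_j$ is $\pm 2\pi \, d\tau_j$. The element of area is therefore $2\pi|\zeta'(t)|^2 \, dt \, d\tau_j(y)$, so that $\int_\D e_j \, d\tau_j \leq 9/2$. Since $\tau \leq \tau_j$, there is by (\ref{scaled}) a set $Y_0 \subseteq \D$ with $\tau(Y_0) \geq c$, on which both curves exist and $e_1, e_2 \leq C_2$, for a constant $C_2$ independent of $\Lambda$.

Let $y \in Y_0$. The length of the $j$th curve is at least $1$ and, by the Cauchy-Schwarz inequality, at most $(C_2 t_j(y))^{1/2} \leq C$. In particular $t_j(y) \geq 1/C_2$. In the same way,
$$
\int_0^{t_j(y)} e^{-\Lambda t} |\zeta'(t)| \, dt \leq \left( \frac{C_2}{2\Lambda} \right)^{1/2} .
$$
The curve ends in a component of $\{ \zeta \in S(0,\rho) : H_j(\zeta) > 1/(2C_2) \}$ on which $H_j$ takes a value at least $1/C_2$. By the choice of $\rho$ there are at most $C$ such components. Select one point in each, and continue the curve within its component to the selected point. The resulting path satisfies (\ref{pathint}), by (\ref{decay2}). Finally, some pair $(p_1,p_2)$ of selected points is reached from a subset $Y$ of $Y_0$ with $\tau(Y) \geq c$.
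\done

Suppose now that (A) holds. By Lemma \ref{lem3}, the function $(g-a_j)/b_0$ has a meromorphic primitive $F_j$ on $D(0,4)$, normalised by $F_j(p_j) = 0$. Lemma \ref{lem4} gives $|F_1 - F_2| \leq C\Lambda^{-1/2}$ on $Y$. But $(F_1 - F_2)' = b/b_0$ has real part at least $1/2$ on the disc, and so $Y$ has diameter at most $C\Lambda^{-1/2}$. By (\ref{scaled}), this contradicts $\tau(Y) \geq c$ if $\Lambda$ is large enough.

Suppose instead that (B) holds. In the variable $\zeta$ the equation for $f$ is
$$
f^{(k)} = \lambda g f, \quad \lambda = (Rs)^k = (\Lambda R/M)^k \to 0 .
$$
Write $Jv = (v, v', \ldots, v^{(k-1)})$. On the paths $\gamma_j$ the function $g$ is bounded, by (\ref{decay2}), so that $f$ is analytic and $Jf \neq 0$ there. Let $f_j$ be the solution of $f_j^{(k)} = \lambda a_j f_j$ with $Jf_j(p_j) = Jf(p_j)$. Gronwall's lemma shows that $|Jf_j|$ is comparable to $|Jf_j(0)|$ throughout $D(0,4)$ and, in view of (\ref{pathint}), that
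\begin{equation}\label{gron}
|Jf(y) - Jf_j(y)| \leq C \lambda \Lambda^{-1/2} |Jf_j(0)| \quad \text{for } y \in Y .
\end{equation}
It may be assumed that $|Jf_2(0)| = 1$, and (\ref{gron}) then implies that $|Jf_1(0)| \leq C$. Hence $F = (f_2 - f_1)/\lambda$ satisfies
$$
F^{(k)} = b f_2 + \lambda a_1 F \ \text{ on } D(0,4), \quad |JF| \leq C\Lambda^{-1/2} \ \text{ on } Y .
$$
It follows that $|F| \leq C$ on $\D$, and so $F^{(k-1)} = P + O(\lambda)$ there, where $P$ is a polynomial such that $P'/b$ is the Taylor polynomial of $f_2$ at $0$ of degree at most $k-1$. Thus $P$ has degree at most $k$, and some coefficient of $P$ has modulus at least $c$, whereas $|P| \leq C\Lambda^{-1/2}$ on $Y$. Consequently $Y$ is covered by $k$ discs of radius $C\Lambda^{-1/(2k)}$, and (\ref{scaled}) again gives a contradiction for large $\Lambda$. This proves Proposition \ref{prop1}.
\done

\section{A local inequality}\label{local}

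Let $q \geq 2$ and let $g, a_1, \ldots, a_q$ be distinct meromorphic functions in the plane. Two cases will be treated together. In case (A) there is no further assumption, and $B_0(Q)$ denotes the number of poles of $g$ in the disc $Q$ with non-zero residue. In case (B) the $a_j$ are constants, $g = f^{(k)}/f$, and $B_0(Q)$ denotes the radius of $Q$. Set
$$
M(Q) = \sum_j \|g - a_j\|_Q, \quad
B(Q) = 1 + B_0(Q) + \sum_j n(Q,a_j) + \sum_{i<j} \|a_i - a_j\|_Q .
$$
For a smooth function $\chi$ of compact support define
\begin{equation}\label{Idef}
I(\chi) = \frac1{2\pi} \int V \Delta\chi \, dA + \sum_{g(w) = \infty} \chi(w), \quad V = \min_j \log|g - a_j| ,
\end{equation}
the poles being repeated according to multiplicity. Call $\chi$ admissible for $Q = D(z_0,R)$ if it is supported in $D(z_0,R/2)$ and satisfies $0 \leq \chi \leq 1$, $|\nabla\chi| \leq R^{-1}$ and $|\Delta\chi| \leq R^{-2}$.

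\begin{prop}\label{prop2}
For each $\varepsilon > 0$ there exists $C_\varepsilon > 0$ such that
$$
I(\chi) \geq -\varepsilon M(Q) - C_\varepsilon B(Q)
$$
for every disc $Q$ and every $\chi$ which is admissible for $Q$.
\end{prop}

Assume that this is false. Then there exist $\varepsilon > 0$, discs $Q_n$ and admissible $\chi_n$ with
\begin{equation}\label{contra}
I(\chi_n) < -\varepsilon M(Q_n) - nB(Q_n) .
\end{equation}
Write $M = M(Q_n)$. Since $I(\chi_n) \geq -M$, it follows that $B(Q_n) = o(M)$ and $M \to \infty$. Map $Q_n$ onto $\D$ by a translation and dilation, and suppress the index. Each pair of targets then gives a sequence of configurations as in Section \ref{common}.

The functions $M^{-1}\log|g - a_j|$ are bounded in $L^1(\D)$ and their Riesz measures have bounded total variation. Hence, after passing to a subsequence, they converge in $L^1_{\rm loc}(\D)$ to functions $w_j$, and the counting measure of the poles of $g$, divided by $M$, converges weakly on $\D$ to a finite measure $\nu$. Let $u_0$ be a subharmonic function with Riesz measure $\nu$. As $a_j$ has $o(M)$ poles, $w_j + u_0$ agrees almost everywhere with a subharmonic function $u_j$.

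\begin{lem}\label{lempair}
Each function $\min\{u_i,u_j\}$ is subharmonic on $\D$.
\end{lem}
\textit{Proof.} It suffices to consider $u_1$ and $u_2$. Set $b = a_2 - a_1$ and $h = (g-a_1)/b$, so that $h - 1 = (g-a_2)/b$. By (\ref{small}),
\begin{equation}\label{hlim}
M^{-1}\log|h| \to w_1, \quad M^{-1}\log|h-1| \to w_2
\end{equation}
in $L^1_{\rm loc}(\D)$. If $h$ is constant for infinitely many indices then so are $w_1$ and $w_2$, and there is nothing to prove; assume therefore that $h$ is non-constant. Put $v_j = \max\{-w_j,0\}$. Then (\ref{hlim}) shows that $w_1^+ = w_2^+$ and $v_1v_2 = 0$ almost everywhere, and so, almost everywhere,
\begin{equation}\label{maxmin}
u := \max\{u_1,u_2\} = u_0 + w_1^+, \quad u_* := \min\{u_1,u_2\} = u - v_1 - v_2 .
\end{equation}
Let $\mu$ be the Riesz measure of $u$.

Fix $K \geq 1$ and let $U_1$ and $U_2$ be the left and right halves of $D(1/2,K)$. Let $G_j$ and $\kappa_j$ be the Green's function and harmonic measure of $U_j$ at the point $j-1$, with $G_j = 0$ outside $U_j$. By symmetry, $\kappa_1$ and $\kappa_2$ agree on the common diameter. Hence the total mass $\ell_K$ of $\kappa = \kappa_1 \vee \kappa_2$ tends to $1$ as $K \to \infty$. Denote by $h^*\kappa$ the integral, with respect to $d\kappa(w)$, of the counting measure of the $w$-points of $h$. Since $\kappa$ has bounded density with respect to arc length,
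$$
\int \log|h - w| \, d\kappa(w) = \ell_K \log^+|h| + O(1) .
$$
Divide by $M$ and take Riesz measures. The counting measures of the poles of $h$ and $g$ differ by $o(M)$, and so (\ref{hlim}) and (\ref{maxmin}) give
\begin{equation}\label{equi}
M^{-1} h^*\kappa \to \ell_K \mu \quad \text{weakly on } \D .
\end{equation}

The functions $V_j = M^{-1} G_j \circ h$ tend to $v_j$ in $L^1_{\rm loc}(\D)$, because
$G_j(w) = \log^+ (1/|w-j+1|) + O(1)$. On passing to a subsequence for which the errors in (\ref{hlim}) are summable on compact sets, the following may be assumed for each $x \in \D$ and almost every $t \in (0, 1-|x|)$. The boundary of $\Omega = D(x,t)$ contains no zeros or $1$-points of any of the functions $h$, the $V_j$ tend to $v_j$ in $L^1(\partial\Omega)$, and (\ref{maxmin}) holds almost everywhere on $\partial\Omega$. Fix such a disc, and write $\mathcal{P}$ and $\mathcal{G}$ for its Poisson integral and Green potential.

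Let $H_j$ solve the Dirichlet problem on $\Omega \cap h^{-1}(U_j)$ with boundary values $V_j$, and let $H_j = 0$ on the rest of $\Omega$. Then $H_j$ is subharmonic on $\Omega$, continuous up to the boundary, and equal to $V_j$ on $\partial\Omega$. In particular $H_j \leq \mathcal{P}[V_j]$, which gives a fixed bound on each compact subset. Since $V_j$ is superharmonic on $h^{-1}(U_j)$,
\begin{equation}\label{HV}
0 \leq H_j \leq V_j .
\end{equation}
This implies (\ref{decay}), as $G_j(w) \leq \log(2K/|w-j+1|)$ on $U_j$, and so Proposition \ref{prop1} applies. Comparing normal derivatives in (\ref{HV}) shows also that the Riesz measure $\tau_j$ of $H_j$ is at most $M^{-1}h^*\kappa_j$. Hence the $\tau_j$ have bounded mass, and
$$
\tau_1 + \tau_2 = \tau_1 \vee \tau_2 + \tau_1 \wedge \tau_2 \leq M^{-1}h^*\kappa + \tau_1 \wedge \tau_2 .
$$
The Poisson-Jensen formula for $H_1 + H_2$ and (\ref{HV}) now yield
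$$
V_1 + V_2 \geq \mathcal{P}[V_1+V_2] - \mathcal{G}[M^{-1}h^*\kappa] - \mathcal{G}[\tau_1 \wedge \tau_2] \quad \text{on } \Omega .
$$
Pass to the limit in the sense of distributions, using (\ref{equi}) and Proposition \ref{prop1}, and then let $K \to \infty$. The result is $v_1 + v_2 \geq \mathcal{P}[v_1+v_2] - \mathcal{G}[\mu]$. Since $u = \mathcal{P}[u] - \mathcal{G}[\mu]$, it follows from (\ref{maxmin}) that $u_* \leq \mathcal{P}[u_*]$ almost everywhere on $\Omega$.

If $u_*(x) > -\infty$ then $u_*(x)$ is the limit of the means of $u_* = u_1 + u_2 - u$ over small discs centred at $x$. Therefore $u_*(x)$ is at most the mean of $u_*$ over $S(x,t)$, for almost every $t$. As $u_*$ is upper semicontinuous, it is subharmonic.
\done

By Lemmas \ref{lemEFS} and \ref{lempair}, the function $\min_j u_j$ has Riesz measure $\mu_* \geq 0$. Now $V/M$ tends to $\min_j u_j - u_0$ in $L^1_{\rm loc}(\D)$, while the rescaled $\chi_n$ are supported in $D(0,1/2)$, are equicontinuous, and have bounded Laplacians. Thus
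$$
M^{-1} I(\chi_n) = \int \chi_n \, d\mu_* + o(1) \geq o(1) .
$$
This contradicts (\ref{contra}), and Proposition \ref{prop2} is proved.
\done

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

Theorems \ref{thm1} and \ref{thm2} correspond to cases (A) and (B) respectively. Assume that the conclusion fails. Then there exist $\eta > 0$ and distinct targets $a_1, \ldots, a_q$, each with positive deficiency, such that $\sum \delta(a_j,g) > 1 + \eta$; necessarily $q \geq 2$. For $r \geq 1$ set
$$
\Sigma(r) = 1 + N_{\rm res}(r,g) + \sum_j T(r,a_j) \quad \text{in case (A)}, \qquad \Sigma(r) = r \quad \text{in case (B)}.
$$
With $V$ as in (\ref{Idef}), put
$$
\Phi(r) = \frac1{2\pi} \int_0^{2\pi} V(re^{i\theta}) \, d\theta + N(r,g) .
$$
At each point, at most one $|g - a_j|$ is less than half the least of the $|a_i - a_l|$ with $i \neq l$. Hence the first main theorem gives
$\Phi(r) = T(r,g) - \sum_j m(r,1/(g-a_j)) + O(\Sigma(r))$, so that, for all large $r$,
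\begin{equation}\label{Phi}
-qT(r,g) - O(\Sigma(r)) \leq \Phi(r) \leq -\eta T(r,g) + O(\Sigma(r)) .
\end{equation}

Choose a smooth function $\psi \geq 0$ on $\R$, supported in $(-2,1/8)$ and convex on $[-1,\infty)$, with $\psi'(0) = -1$. Take $L > 1$ so large that
\begin{equation}\label{Ldef}
\frac{q}{L} \int_\R |\psi''(y)| \, dy \leq \frac{\eta}2 .
\end{equation}
For large $m \in \N$ define $t_m$ by $T(e^{t_m},g) = L^m$, and set $d_m = t_m - t_{m-1}$. Then $\sum d_m = \infty$. In case (A) let $E$ be a set of finite measure such that $\Sigma(e^t) = o(T(e^t,g))$ as $t \to \infty$ outside $E$, and in case (B) let $E$ be empty.

\begin{lem}\label{lemseq}
There exists $D > 0$ such that, as $m \to \infty$ through a suitable sequence,
\begin{equation}\label{seq}
d_m \leq D, \quad T(e^{t_m + d_m/4},g) \leq L^{m+1}, \quad \Sigma(e^{t_m + d_m/4}) = o(L^m) .
\end{equation}
\end{lem}
\textit{Proof.} In case (A), suppose first that $d_m \to \infty$. Then $g$ has order $0$ and $T(2r,g) \leq L^2 T(r,g)$ for large $r$, from which it follows that $\Sigma(r) = o(T(r,g))$ without exceptional set. Thus $(g-a_1)/(a_2-a_1)$ has order $0$ and two deficient values, namely $0$ and $1$. This is impossible, because a function with two deficient values has positive lower order \cite{EF}. Hence there exist $D > 0$ and arbitrarily large $m_0$ with $d_{m_0} \leq D$.

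In case (B) the sequence $L^m e^{-t_m}$ is unbounded, by (\ref{growth}). Set $D = \log L$, and take arbitrarily large $m_0$ at which this sequence exceeds all its previous terms. Then $d_{m_0} \leq D$ once more.

Call $m$ good if $d_{m+1} \geq d_m/2$ and the right half of $[t_m,t_{m+1}]$ is not contained in $E$. If $m$ is not good then $d_{m+1} \leq \max\{d_m/2, 2e_m\}$, where $e_m$ is the measure of $E \cap [t_m,t_{m+1}]$. Since $\sum e_m$ converges and $\sum d_m$ diverges, there is a least good $m \geq m_0$, and if $m_0$ is large then $d_i \leq D$ for $m_0 \leq i \leq m$. The interval $[t_m + d_m/4, t_{m+1}]$ contains a point not in $E$. This proves the first two assertions of (\ref{seq}) and, in case (A), the third. In case (B) the third holds because $L^i e^{-t_i}$ is non-decreasing for $m_0 \leq i \leq m$.
\done

Let $m$ be as in Lemma \ref{lemseq}, write $t = t_m$, $d = d_m$ and $r' = e^{t+d/4}$, and set
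$$
\chi(z) = \psi\left( \frac{\log|z| - t}{d} \right) .
$$
Using polar coordinates in (\ref{Idef}), and integrating by parts twice in the sum over the poles, gives
$$
d \cdot I(\chi) = \int_\R \Phi(e^{t + yd}) \psi''(y) \, dy .
$$
Here $T(e^{t+yd},g) \leq L^{m-1}$ for $y \leq -1$ and $T(e^{t+yd},g) \geq L^m$ for $y \geq 0$. Moreover, $\psi'' \geq 0$ on $[-1,\infty)$ and $\int_0^\infty \psi'' = 1$. Therefore (\ref{Phi}), (\ref{Ldef}) and (\ref{seq}) imply that
\begin{equation}\label{upper}
d \cdot I(\chi) \leq -\frac{\eta}2 L^m + o(L^m) .
\end{equation}

To obtain a lower bound, let $c$ and $C$ denote positive constants independent of $m$. Since $d \leq D$, there exist at most $C/d$ discs $Q_i$ of radius $cde^t$, with bounded overlap and contained in the annulus $-3d < \log|z| - t < d/6$, such that the concentric discs of one quarter the radius cover the support of $\chi$. A partition of unity gives $\chi = C\sum\chi_i$, with each $\chi_i$ admissible for $Q_i$. For a fixed meromorphic function $\varphi \not\equiv 0$, the first main theorem and the inequality $n(e^{t+d/6},\varphi) \leq 12N(r',\varphi)/d$, applied also to $1/\varphi$, yield
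$$
d \sum_i \|\varphi\|_{Q_i} \leq C\, T(r',\varphi) + O(1) .
$$
The remaining terms of $B(Q_i)$ are estimated in the same way, the sum of the radii in case (B) being at most $Ce^t$. Thus, by (\ref{seq}),
$$
d \sum_i M(Q_i) \leq CL^m, \quad d \sum_i B(Q_i) \leq C\Sigma(r') = o(L^m) .
$$
Applying Proposition \ref{prop2} to each $\chi_i$ and summing gives $d \cdot I(\chi) \geq -C\varepsilon L^m - o(L^m)$, with $C$ independent of $\varepsilon$. For small $\varepsilon$ this contradicts (\ref{upper}), and both theorems are proved.
\done

\end{document}
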